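\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}

\def\cqfd{\mbox{ }\nolinebreak\hfill\rule{2.5mm}{2.5mm}\medbreak\par}
\def\R{\mathbb{R}}
\def\G{\mathbb{G}}
\def\LL{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{pro}[theo]{\textsc{Proposition}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{cor}[theo]{\textsc{Corollary}}

\title{Centered Hardy-Littlewood maximal functions\\ under a Laplacian comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-1.5cm}

{\bf Abstract.} Let $X$ be a complete Riemannian or sub-Riemannian manifold on which $\Delta d^2\le 2N$ and whose balls grow at least like $r^Q$. We show that, up to logarithms of $N$, the centered Hardy-Littlewood maximal function $M$ is controlled by the gap $N-Q$ in place of the dimension. In particular, Stein's dimension-free theorem holds with no symmetry: on an $n$-manifold with $\mathrm{Ric}\ge0$ and asymptotic volume ratio $\theta>0$, we have $\|M\|_{p\to p}\le C_p/\theta$ for all $p>1$, and the weak $(1,1)$ norm is at most $C\theta^{-1}\ln n$. For the Carnot-Carath\'eodory balls of a Carnot group we obtain $\|M\|_{p\to p}\le C_p(1+N-Q)^2$.

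\medskip
{\bf Mathematics Subject Classification (2020):} 42B25, 53C21, 53C17, 43A80

\medskip
{\bf Key words and phrases:} Maximal function; dimension-free estimates; Ricci curvature; measure contraction property; Carnot groups; damped wave equation

\section{Introduction}

Consider a connected manifold $X$ with a smooth Riemannian or sub-Riemannian structure (bracket generating, possibly of varying rank) and a smooth positive measure $\mu$. Let $d$ be the associated distance, which we suppose complete, $\nabla$ the horizontal gradient and $\Delta=\mathrm{div}_\mu\nabla$. Put $d_y=d(\cdot,y)$, $V(x,r)=\mu(B(x,r))$ and
\[
A_rf(x)=\frac1{V(x,r)}\int_{B(x,r)}f\,d\mu,\qquad Mf=\sup_{r>0}A_r|f| .
\]

We work under two hypotheses, with parameters $N\ge2$, $0\le Q\le N$ and $K\ge1$. The first is the Laplacian comparison
\begin{equation}\label{LC}
\Delta d_y^2\le 2N\quad\mbox{in the sense of distributions},\qquad\forall y\in X .
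\end{equation}
The second is a lower bound on the growth of the volume:
\begin{equation}\label{VG}
V(y,r)\le K\Big(\frac rR\Big)^Q V(x,R),\qquad \forall\, 0<r\le R,\quad d(x,y)<R .
\end{equation}

On an $n$-manifold with $\mathrm{Ric}\ge0$, \eqref{LC} is the classical comparison theorem, with $N=n$. More generally, suppose that $d_y$ is smooth on an open set of full measure, and let $\Phi_t$ be the geodesic contraction of ratio $t$ towards $y$. The measure contraction property $\mathrm{MCP}(0,N)$ gives $\int\varphi\circ\Phi_t\,d\mu\le t^{-N}\int\varphi\,d\mu$ for $0\le\varphi\in C_c^\infty$. Differentiating at $t=1$ yields \eqref{LC}.

The main result is the following.

\begin{theo}\label{TH}
Assume \eqref{LC} and \eqref{VG}, and put $D=1+(N-Q)\ln N$. Then
\begin{align}
\|Mf\|_p&\le C_p\,K\,D^{1/p}\,\|f\|_p,\qquad 1<p<\infty,\label{MP}\\
\|Mf\|_{L^{1,\infty}}&\le C\,K\,D\,\ln N\,\|f\|_1,\label{M1}
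\end{align}
where $C$ is absolute and $C_p$ depends only on $p$.
\end{theo}

Let $\omega_n$ be the volume of the unit ball of $\R^n$. If $\mathrm{Ric}\ge0$ and $\theta=\lim_{r\to\infty}V(x,r)/(\omega_nr^n)$, the Bishop-Gromov inequality gives $\theta\omega_nr^n\le V(x,r)\le\omega_nr^n$. Taking $N=Q=n$ and $K=1/\theta$, we get

\begin{cor}\label{COR}
On every complete Riemannian manifold of dimension $n\ge2$ with $\mathrm{Ric}\ge0$ and $\theta>0$,
\[
\|Mf\|_p\le \frac{C_p}{\theta}\|f\|_p\quad(1<p<\infty),\qquad
\|Mf\|_{L^{1,\infty}}\le \frac{C\ln n}{\theta}\|f\|_1 .
\]
\end{cor}

Some hypothesis on the volume is needed: under $\mathrm{Ric}\ge0$ alone, these norms can grow exponentially with $n$ (Appendix II).

On a Carnot group, \eqref{VG} holds with $K=1$ and $Q$ the homogeneous dimension. There the logarithm in \eqref{MP} can be removed.

\begin{theo}\label{THC}
Let $\G$ be a Carnot group of homogeneous dimension $Q$ whose Carnot-Carath\'eodory distance satisfies \eqref{LC}. Then
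\[
\|Mf\|_p\le C_p\,(1+N-Q)^2\,\|f\|_p,\qquad 1<p<\infty .
\]
\end{theo}

Every Carnot group of step two satisfies $\mathrm{MCP}(0,N)$ for some $N$ \cite{BaR20}. One can take $N-Q=1$ on Heisenberg groups \cite{J09} and on all Carnot groups of corank one \cite{R16}, and $N-Q=m$ on generalized H-type groups of corank $m$ \cite{BR18}. Thus the $L^p$ bounds are uniform over all groups of corank one, whatever their dimension and structure constants. On generalized H-type groups the $L^p$ norm is at most $C_pm^2$, and the weak $(1,1)$ norm is at most $Cm\ln^2Q$. Theorem \ref{TH} also gives the weak type bound $C\ln^2(n+1)$ for the Carnot-Carath\'eodory balls of the Grushin operator on $\R^n\times\R$ (Appendix I).

\medskip
Let us recall the earlier work. In $\R^n$, the dimension-free $L^p$ bound is due to Stein \cite{S82,SS83}. Stein and Str\"omberg \cite{SS83} obtained the weak type bound $O(n)$, which Spector and Stockdale \cite{SpS26} recently lowered to $O(\sqrt n\ln n)$. Dimension-free $L^p$ bounds were proved by Zienkiewicz \cite{Z05} on Heisenberg groups, and by H.-Q. Li for Grushin operators \cite{Li12} and on hyperbolic spaces \cite{Li13}. Li proved the weak type bound $O(n)$ on Heisenberg groups \cite{Li09} and for Grushin operators \cite{Li12}; see \cite{LQ14} and \cite{BL26} for H-type and generalized H-type groups. These proofs rely on the symmetries or the explicit kernels of each space, and \cite[Appendice I]{Li12} asks for an approach valid in a general situation. The general result available so far is that of Naor and Tao \cite{NT10}, which gives here a weak type bound of order $N\ln N$ for fixed $K$. Theorem \ref{TH} improves on it as soon as $N-Q$ is small compared with $N/\ln N$. We do not claim that the logarithms in \eqref{M1} are optimal.

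\medskip
The idea of the proof is as follows. In $\R^n$, the ball averages solve the Euler-Poisson-Darboux equation. Under \eqref{LC}, one half of this equation survives: if $f\ge0$ and $r=e^{s/N}$, then $v=r^{-N}\int_{B(x,r)}f\,d\mu$ satisfies
\[
v_{ss}+v_s=\frac{r^2}{N^2}\Delta v-E,\qquad E\ge0,
\]
and the total mass of $E$ is controlled by the initial mass of $v$. Without the term $v_{ss}$, the heat semigroup would dominate $v$, as in the comparison theorem of Cheeger and Yau \cite{CY81}. Averaging in $s$ over a large fixed length costs only a constant, and it makes $v_{ss}$ a perturbation. For $p>1$ we treat this perturbation by maximal parabolic regularity. For $p=1$ we use a truncated energy estimate, as is usual for equations with measure data \cite{BG89}, and then sum over $\ln N$ dyadic scales. A similar count of scales produces the logarithm in the bound of \cite{SpS26} for the Euclidean heat maximal operator.

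\medskip
The differential inequality is established in Section \ref{S2}. The local estimates for $p=1$ and $p>1$ are proved in Sections \ref{S3} and \ref{S4}. Theorem \ref{TH} is deduced in Section \ref{S5}, and Theorem \ref{THC} in Section \ref{S6}.

\subsection{Notations and standard facts}

The letters $c$ and $C$ stand for positive absolute constants; subscripts indicate any further dependence.

Balls are relatively compact, and $|\nabla d_y|=1$ a.e. (see \cite{Ch99}, \cite{HK00}), so spheres are negligible. A compactly supported $d$-Lipschitz function is a limit of test functions, uniformly and in energy. It can therefore be paired with a Laplacian which is a measure, and the usual chain rule holds for such Laplacians.

Let $L$ be the self-adjoint closure of $-\Delta$, $P_t=e^{-tL}$ and $R_h=(I+hL)^{-1}$. The operators $P_t$ and $R_h$ have nonnegative symmetric kernels of integral at most $1$. They are contractions on every $L^p$, and from finite measures to $L^1$. If $\varphi$ is Lipschitz with compact support and $\Delta\varphi$ is a measure, then $R_h\Delta\varphi=(R_h\varphi-\varphi)/h$.

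We use three results on symmetric sub-Markovian semigroups. For $1<p<\infty$ and $P^*f=\sup_t|P_tf|$, we have (\cite{S70}, \cite{Co83})
\begin{equation}\label{ST}
\|P^*f\|_p\le C_p\|f\|_p,\qquad
\Big\|\Big(\int_0^\infty|t\partial_tP_tf|^2\frac{dt}t\Big)^{1/2}\Big\|_p\le C_p\|f\|_p .
\end{equation}
If $z$ is smooth and compactly supported in $t$, with values in the $L^p$ domain of $L$, then (\cite{La87})
\begin{equation}\label{LA}
\|z_t\|_{L^p(\R\times X)}+\|Lz\|_{L^p(\R\times X)}\le C_p\|z_t+Lz\|_{L^p(\R\times X)} .
\end{equation}
The constants do not depend on the semigroup, as one sees by applying these results to a disjoint union of spaces.

\section{A damped wave inequality for the ball averages}\label{S2}

We assume \eqref{LC} throughout, and put $\alpha(s)=N^{-2}e^{2s/N}$.

\begin{lem}\label{LW}
Let $\nu$ be a finite positive measure with compact support, and let
\[
v(s,x)=e^{-s}\nu\big(B(x,e^{s/N})\big),\qquad m(s)=\int_Xv(s,x)\,d\mu(x).
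\]
Then $E=\alpha\Delta v-v_{ss}-v_s$ is a positive measure on $\R\times X$, whose marginal on $\R$ is $-(m''+m')$. Moreover $m$ is nonincreasing and $E((0,\infty)\times X)\le m(0)$.
\end{lem}

{\bf Proof.} Fix $y$ and let $\ell=N\ln d_y$. Away from $y$, \eqref{LC} and $|\nabla d_y|=1$ give
\[
|\nabla\ell|^2=\frac1{\alpha(\ell)},\qquad \Delta\ell\le\frac{1-2/N}{\alpha(\ell)} .
\]
For $0\le\varphi\in C_c^\infty(\R)$, put $\Theta(\ell)=\int_\ell^\infty\alpha(s)\varphi(s)e^{-s}ds$. This function of $x$ is constant near $y$. Since $\Theta'\le0$,
\[
\Delta\,\Theta(\ell)\ge\frac{\Theta''(\ell)+(1-2/N)\Theta'(\ell)}{\alpha(\ell)}
=-e^{-\ell}\varphi'(\ell)=\int_\ell^\infty(\varphi''-\varphi')e^{-s}ds .
\]
Integrating against $d\nu(y)$, we get $\Delta\int\alpha\varphi v\,ds\ge\int(\varphi''-\varphi')v\,ds$. So the distribution $E$ is nonnegative on products of nonnegative test functions, and hence it is a positive measure.

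For $s$ in a bounded interval, $v(s,\cdot)$ is supported in a fixed compact set. Integrating over $X$ gives the marginal of $E$. Thus $m+m'=e^{-s}(e^sm)'$ is a nonincreasing function. It is nonnegative, because $e^sm(s)=\int V(y,e^{s/N})\,d\nu(y)$ is nondecreasing. As $e^sm(s)\to0$ when $s\to-\infty$,
\[
m(s)=\int_{-\infty}^se^{\sigma-s}(m+m')(\sigma)\,d\sigma\ge(m+m')(s).
\]
Therefore $m'\le0$, and $E((0,\infty)\times X)\le(m+m')(0^+)\le m(0)$. \cqfd

With $\nu=\delta_y$ we recover the Bishop-Gromov inequality:
\begin{equation}\label{BG}
r\longmapsto r^{-N}V(y,r)\quad\mbox{is nonincreasing.}
\end{equation}
When $N<100$, the measure is thus doubling with an absolute constant, and both theorems follow from the Vitali lemma. {\em From now on, $N\ge100$.}

For $a>0$, define
\[
T_af(x)=\sup_{a\le r\le Na}\Big(\frac ar\Big)^N\int_{B(x,r)}\frac{|f(y)|}{V(y,a)}\,d\mu(y).
\]
The two following propositions are the core of the paper.

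\begin{pro}\label{P1}
We have $\|T_af\|_{L^{1,\infty}}\le C\ln N\,\|f\|_1$.
\end{pro}

\begin{pro}\label{P2}
Suppose also that $V(x,r)\le KV(y,r)$ whenever $d(x,y)<r$. Then $\|T_af\|_p\le C_pK^{1-1/p}\|f\|_p$ for $1<p<\infty$.
\end{pro}

\subsection{Regularization}\label{SR}

After rescaling the metric, we may suppose that $a=1$. By monotone convergence, we may take $f\ge0$ bounded with compact support. Let $v$ and $E$ be given by Lemma \ref{LW} for $d\nu=f\,d\mu/V(\cdot,1)$. Then $m(0)=\|f\|_1$ and
\[
T_1f=\sup_{0\le s\le S}v(s),\qquad S=N\ln N .
\]

Choose $\chi\in C_c^\infty((0,S+3))$ with $0\le\chi\le1$, $\chi=1$ on $[1,S+2]$ and $|\chi'|+|\chi''|\le C$. Let $\r@$\hspace{0pt}be\footnote{Here and below the weight is denoted by $\rho$.} a smooth weight $\rho\ge0$ on $\R$, with $\rho\ge1/2$ on $[-2,2]$. It will be specified in each of the next two sections. With $*$ denoting convolution in $s$, put
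\[
\rho_1(s)=e^{2s/N}\rho(s),\qquad \rho_2=\rho_1-\rho,
\]
\[
u=\rho*(\chi v),\qquad b=(\rho_2+\rho_2')*(\chi v).
\]
The functions $u$ and $b$ are smooth in $s$. Together with their $s$-derivatives, they are Lipschitz in $x$ and vanish outside a fixed compact subset of $X$. Since $e^sv$ is nondecreasing, for $0\le s\le S$ we have $u(s)\ge\frac12\int_{s+1}^{s+2}v\ge\frac12e^{-2}v(s)$. Hence
\begin{equation}\label{DOM}
T_1f\le15\sup_{0\le s\le S}u(s).
\end{equation}

Lemma \ref{LW} gives
\[
(\partial_s^2+\partial_s-\alpha\Delta)(\chi v)=2(\chi'v)_s+(\chi'-\chi'')v-\chi E .
\]
We convolve this with $\rho_1$ and note that $\rho_1*(\alpha\chi v)=\alpha u$. The result is
\begin{equation}\label{EQ}
u_s+u_{ss}+b_s-\alpha\Delta u=g,\qquad g=g_0-\rho_1*(\chi E)\le g_0,
\end{equation}
where
\begin{equation}\label{G0}
g_0=2\rho_1'*(\chi'v)+\rho_1*\big((\chi'-\chi'')v\big).
\end{equation}
Each $g(s)$ is a finite measure on $X$. Since $\chi'$ is supported in two intervals of length $1$, Lemma \ref{LW} yields
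\begin{equation}\label{G1}
\int_\R|g(s)|(X)\,ds\le C\big(\|\rho_1\|_1+\|\rho_1'\|_1\big)\|f\|_1 .
\end{equation}

\section{Proof of Proposition \ref{P1}}\label{S3}

We take $\rho(s)=1/\cosh(s/8)$, so that
\begin{equation}\label{SLOW}
|u_s|\le u/8 .
\end{equation}
As $N\ge100$, the right-hand side of \eqref{G1} is at most $C\|f\|_1$. By \eqref{DOM} and homogeneity, it is enough to show that
\begin{equation}\label{GOAL}
\mu\Big\{\sup_{0\le s\le S}u(s)>2\Big\}\le C\ln N\,\|f\|_1 .
\end{equation}

\subsection{A truncated energy estimate}

Let $\psi(u)=u/(1+u)$. For $u\ge0$ we have $0<\psi'\le1$, $u\psi'\le1$ and $|\psi''|=2\psi'/(1+u)$. By \eqref{SLOW}, $|\psi''(u)u_s|\le\psi'(u)/4$. We claim that
\begin{equation}\label{EN}
\iint\psi'(u)\big(u_s^2+\alpha|\nabla u|^2+b^2+b_s^2\big)\,d\mu\,ds\le C\|f\|_1 .
\end{equation}

For $j=0,1,2$ we have $|\rho_2^{(j)}(s)|\le CN^{-1}(1+|s|)e^{2|s|/N}\rho(s)$. By the Cauchy-Schwarz inequality, $b^2+b_s^2\le u\cdot\big(\rho_3*(\chi v)\big)$, where
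\[
\rho_3=CN^{-2}(1+|s|)^2e^{4|s|/N}\rho,\qquad \|\rho_3\|_1\le CN^{-2}.
\]
So the last two terms of \eqref{EN} contribute at most $CN^{-2}(S+3)\|f\|_1\le C\|f\|_1$.

Next, pair \eqref{EQ} with $\psi(u)+2\psi'(u)u_s$, which is bounded by $2$ in absolute value. We integrate by parts in $x$ and in $s$. There are no boundary terms, since all the integrands decay exponentially in $s$. On the left-hand side, the multiplier $\psi(u)$ gives
\[
\iint\big[\alpha\psi'|\nabla u|^2-\psi'u_s(u_s+b)\big].
\]
Since $\alpha'=2\alpha/N$, the multiplier $2\psi'(u)u_s$ gives
\[
\iint\Big[2\psi'u_s^2-\psi''u_s^3+2\psi'u_sb_s+\alpha\Big(\psi''u_s-\frac2N\psi'\Big)|\nabla u|^2\Big].
\]
Adding these and using \eqref{G1}, we find
\[
\frac12\iint\psi'\big(u_s^2+\alpha|\nabla u|^2\big)\le C\|f\|_1+\iint\psi'|u_s|\big(|b|+2|b_s|\big).
\]
The Cauchy-Schwarz inequality now gives \eqref{EN}.

Put $U=\psi(u)$ and $W=\psi'(u)(u_s+b)$. By \eqref{EQ} and the chain rule,
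\begin{equation}\label{EU}
(U+W)_s=\alpha\Delta U+\tilde g,\qquad
\tilde g=\psi'(u)g+\psi''(u)\big(u_s(u_s+b)-\alpha|\nabla u|^2\big).
\end{equation}
From \eqref{G1} and \eqref{EN},
\begin{equation}\label{EU2}
\int_\R\Big(\alpha\|\nabla U\|_2^2+\|W\|_2^2+|\tilde g|(X)\Big)ds\le C\|f\|_1 .
\end{equation}

\subsection{Summation over the scales}

Choose an integer $j_*$ with $N\le2^{j_*}<2N$. Cover $[0,S]$ by at most $1+\ln N$ consecutive dyadic intervals $J$ of length $2^{j_*}$. Put $\alpha_J=\min_J\alpha$, so that $\alpha\le e^4\alpha_J$ on $J$. Let $G_J=\int_J|\tilde g(s)|\,ds$, a finite measure on $X$. The mean value in $s$ over an interval $I$ is written $\langle\cdot\rangle_I$.

Let $I\subset J$ be a dyadic interval of length $2^j$, $1\le j\le j_*$, and write $R^I=R_{2^j\alpha_J}$. By \eqref{EU}, the function $Z=R^I(U+W)$ satisfies
\[
Z_s=\frac{\alpha}{2^j\alpha_J}(R^IU-U)+R^I\tilde g .
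\]
For a.e. $x$, its oscillation on $I$ is therefore at most $C\langle|U-R^IU|\rangle_I+R^IG_J$. Now $U=Z+(U-R^IU)-R^IW$. So if $I'$ is one of the two halves of $I$,
\begin{equation}\label{STEP}
|\langle U\rangle_{I'}-\langle U\rangle_I|\le C\big\langle|U-R^IU|^2+|R^IW|^2\big\rangle_I^{1/2}+R^IG_J .
\end{equation}

Define two functions on $X$:
\[
F_1=\sum_J\Big(\langle u\rangle_J+\sum_{j=1}^{j_*}R_{2^j\alpha_J}G_J\Big),\qquad
F_2=\sum_I\big\langle|U-R^IU|^2+|R^IW|^2\big\rangle_I ,
\]
the last sum being over all the intervals $I$ above. Since $\|u(s)\|_1\le C\|f\|_1$, \eqref{EU2} gives
\[
\|F_1\|_1\le C\ln N\,\|f\|_1 .
\]
For $\lambda\ge0$ we have $\sum_j2^{-j}\big(\frac{2^j\lambda}{1+2^j\lambda}\big)^2\le C\lambda$. By the spectral theorem and \eqref{EU2},
\begin{align*}
\|F_2\|_1&\le\sum_J\int_J\sum_{j\ge1}2^{-j}\Big(\|U-R_{2^j\alpha_J}U\|_2^2+\|W\|_2^2\Big)ds\\
&\le C\int_\R\big(\alpha\|\nabla U\|_2^2+\|W\|_2^2\big)\,ds\le C\|f\|_1 .
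\end{align*}

Suppose that $u(s,x)>2$ for some $s\in[0,S]$, and let $I_0\subset J$ be a unit dyadic interval containing $s$. By \eqref{SLOW}, $u(\cdot,x)>1$ on $I_0$. Sum \eqref{STEP} along the $j_*$ steps leading from $J$ to $I_0$, and use $U\le u$ and the Cauchy-Schwarz inequality. Outside a null set of points $x$, we obtain
\[
\frac12<\langle U\rangle_{I_0}(x)\le F_1(x)+C\big(j_*F_2(x)\big)^{1/2}.
\]
Thus $F_1(x)>1/4$ or $F_2(x)>c/j_*$, and Chebyshev's inequality proves \eqref{GOAL}. \cqfd

\section{Proof of Proposition \ref{P2}}\label{S4}

In this section $\|\cdot\|$ is the norm of $L^p(\R\times X,ds\,d\mu)$, and $\beta=K^{1-1/p}\|f\|_p$.

If $r\ge1$ and $d(x,y)<r$, then \eqref{BG} gives $r^NV(y,1)\ge V(y,r)\ge V(x,r)/K$. So for $s\ge0$, the linear map $f\mapsto v(s)$ has norm at most $K$ on $L^\infty$. It has norm at most $1$ on $L^1$. Hence
\begin{equation}\label{VP}
\|v(s)\|_p\le\beta\quad(s\ge0),\qquad N^{-1}\|\chi v\|\le N^{-1}(S+3)^{1/p}\beta\le C_p\beta .
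\end{equation}

Put $t(s)=e^{2s/N}/(2N)$. Then $\partial_s+\alpha L=\alpha(\partial_t+L)$, and $\alpha$ varies by a bounded factor on intervals of length $2N$. Take a smooth partition of unity subordinate to such intervals, with derivatives $O(1/N)$. Applying \eqref{LA} to each piece and summing the $p$-th powers, we get
\begin{equation}\label{MR}
\|z_s\|+\|\alpha Lz\|\le C_p\big(\|z_s+\alpha Lz\|+N^{-1}\|z\|\big)
\end{equation}
for every smooth function $z$ of $s$ with values in the $L^p$ domain of $L$.

\subsection{Choice of the weight}

Fix a Schwartz function $\rho_0\ge0$, with $\rho_0\ge1$ on $[-2,2]$, whose Fourier transform is supported in $[-1,1]$. Fix a Schwartz function $\gamma$ whose Fourier transform equals $1$ on $[-1,1]$. Fix also $\zeta\in C_c^\infty((-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. For a number $0<\varepsilon<1$, which will depend only on $p$, we take
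\[
\rho(s)=\rho_0(\varepsilon s)\zeta(s/N),\qquad \gamma_\varepsilon(s)=\varepsilon\gamma(\varepsilon s).
\]
Then $u$ and $b$ vanish unless $-N<s<S+3+N$.

Convolution with $\gamma_\varepsilon$ reproduces $\rho_0(\varepsilon\,\cdot)$, and $\rho_0$ decays rapidly. Therefore $\rho-\gamma_\varepsilon*\rho$ and $\rho_2$, as well as their first two derivatives, have $L^1$ norm at most $C_\varepsilon/N$. Let $O(\beta)$ denote any function of norm $\|\cdot\|\le C_{p,\varepsilon}\beta$. By \eqref{VP},
\begin{equation}\label{NEG}
\begin{gathered}
b,\ b_s,\ N^{-1}u,\ N^{-1}u_s=O(\beta),\\
u_s=\gamma_\varepsilon'*u+O(\beta),\qquad u_{ss}=\gamma_\varepsilon'*u_s+O(\beta).
\end{gathered}
\end{equation}

\subsection{Estimate of $u_s$ and $u_{ss}$}

Write $R=R(s)=R_{\alpha(s)}$. Then $\alpha LR=I-R$, and $R'=-\frac2NR(I-R)$ has norm at most $4/N$ on $L^p$.

The map $f\mapsto Rg$ is linear. By \eqref{G1}, its norm from $L^1(X)$ to $L^1(\R\times X)$ is at most $C_\varepsilon$. By \eqref{EQ},
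\[
Rg=R(u_s+u_{ss}+b_s)+(I-R)u ,
\]
so its norm from $L^\infty(X)$ to $L^\infty(\R\times X)$ is at most $C_\varepsilon K$. The Riesz-Thorin theorem gives $Rg=O(\beta)$.

Let $z=Ru$. From \eqref{EQ} and \eqref{NEG},
\[
z_s=Ru_s+O(\beta),\qquad z_s+\alpha Lz=-Ru_{ss}+O(\beta).
\]
Since $\|R(s)-R(s-\sigma)\|_{p\to p}\le4|\sigma|/N$, \eqref{NEG} also gives
\[
Ru_{ss}=\gamma_\varepsilon'*(Ru_s)+O(\beta)=\gamma_\varepsilon'*z_s+O(\beta).
\]
Now $\|\gamma_\varepsilon'\|_1\le C\varepsilon$ and $\alpha Lz=u-z$. So \eqref{MR} yields
\[
\|z_s\|+\|u-z\|\le C_p\,\varepsilon\,\|z_s\|+C_{p,\varepsilon}\beta .
\]
We fix $\varepsilon=\varepsilon(p)$ so that the first term on the right, which is finite, can be absorbed. Then $z_s$ and $u-z$ are $O(\beta)$. By \eqref{NEG},
\[
u_s=\gamma_\varepsilon*z_s+\gamma_\varepsilon'*(u-z)+O(\beta)=O(\beta),
\]
and consequently $u_{ss}=O(\beta)$. With $H=u_s+b$, we have shown that
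\begin{equation}\label{HH}
u_s-\alpha\Delta u=g-H_s,\qquad \|H\|+\|H_s\|\le C_p\beta .
\end{equation}

\subsection{Comparison with the heat semigroup}

Put
\[
Y(s)=\int_{-\infty}^se^{-(s-\sigma)/N}P_{t(s)-t(\sigma)}H(\sigma)\,d\sigma .
\]
As $H$ is smooth and compactly supported in $s$, the function $Y$ is smooth with values in the domain of $L$. It vanishes for $s\le-N$, and
\[
Y_s+\alpha LY+N^{-1}Y=H,\qquad \|Y\|\le N\|H\| .
\]
Let $w=Y_s$. By \eqref{MR}, $\|w\|+\|\alpha LY\|\le C_p\beta$. Differentiating the equation of $Y$, we obtain
\[
w_s+\alpha Lw=H_s-N^{-1}(2\alpha LY+w).
\]
A second application of \eqref{MR} gives $\|w_s\|\le C_p\beta$. Since $\sup_s|w|^p\le p\int|w|^{p-1}|w_s|\,ds$,
\begin{equation}\label{WW}
\big\|\sup_s|w(s)|\big\|_p\le C_p\beta .
\end{equation}

We now use the sign of $E$. By \eqref{HH} and \eqref{EQ},
\[
(\partial_s-\alpha\Delta)(u+w)\le h,\qquad h=|g_0|+N^{-1}|2\alpha LY+w| ,
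\]
and $u+w=0$ for $s\le-N$. Apply $R_\delta$ to this inequality, use Duhamel's formula and the positivity of $P_t$, and let $\delta\to0$. For $0\le s\le S$ we get
\[
u(s)\le|w(s)|+\int_{-N}^sP_{t(s)-t(\sigma)}h(\sigma)\,d\sigma\le|w(s)|+\int_{-N}^SP^*h(\sigma)\,d\sigma .
\]
Finally, \eqref{G0}, \eqref{VP} and H\"older's inequality give
\[
\int_{-N}^S\|h(\sigma)\|_p\,d\sigma\le C_p\beta+C_pN^{-1}(N+S)^{1-1/p}\beta\le C_p\beta .
\]
The proposition follows from \eqref{ST}, \eqref{WW} and \eqref{DOM}. \cqfd

\section{Proof of Theorem \ref{TH}}\label{S5}

For an interval $I\subset(0,\infty)$, put $M_If=\sup_{r\in I}A_r|f|$. Let $a\le a'\le Na$ satisfy $(a'/a)^{N-Q}\le e$. If $a\le r\le a'$ and $d(x,y)<r$, then \eqref{VG} gives $V(y,a)\le eK(a/r)^NV(x,r)$. Therefore
\begin{equation}\label{PIECE}
M_{[a,a']}f\le eK\,T_af .
\end{equation}
Any interval $[r,Nr]$ is the union of $\lceil D\rceil$ such intervals. The extra hypothesis of Proposition \ref{P2} is the case $r=R$ of \eqref{VG}. So Propositions \ref{P1} and \ref{P2} yield, for $1<q<\infty$,
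\[
\|M_{[r,Nr]}\|_{L^1\to L^{1,\infty}}\le CKD\ln N,\qquad
\|M_{[r,Nr]}\|_{q\to q}\le C_qK^{2-1/q}D^{1/q}.
\]

We conclude with the localization theorem of Naor and Tao \cite[Theorem 1.1]{NT10}. It states in particular that if a metric measure space satisfies $V(x,(1+\frac1N)r)\le5V(x,r)$ for all $x$ and $r$, then
\[
\|M\|_{L^q\to L^{q,\infty}}\le C\Big(1+\sup_{r>0}\|M_{[r,Nr]}\|_{L^q\to L^{q,\infty}}\Big),\qquad q\ge1 .
\]
Its hypothesis holds by \eqref{BG}. The case $q=1$ gives \eqref{M1}. For $p>1$, take $q=(p+1)/2$ and interpolate with $\|M\|_{\infty\to\infty}=1$. The Marcinkiewicz theorem gives
\[
\|M\|_{p\to p}\le C_p\big(K^{2-1/q}D^{1/q}\big)^{q/p}=C_pKD^{1/p}.
\]
This is \eqref{MP}. \cqfd

\section{Proof of Theorem \ref{THC}}\label{S6}

Here $X=\G$, $\mu$ is a Haar measure and $V(x,r)=V_1r^Q$. The $A_r$ are self-adjoint convolution operators. Put $k=N-Q$, $\kappa=1+k$ and $\LL=L/N$. We need two lemmas, whose proofs are postponed to the end of the section.

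\begin{lem}\label{LH}
For $f\in L^2$,
\[
\int_1^2\big(\|\partial_rA_rf\|_2^2+\|\LL^{1/2}A_rf\|_2^2\big)\,dr\le C\kappa^2\|f\|_2^2 .
\]
\end{lem}

\begin{lem}\label{LB}
If $f={\bf 1}_{[0,\lambda]}(\LL)f$, then $\int_1^2\|A_rf-f\|_2^2\,dr\le C\kappa^2\lambda\|f\|_2^2$.
\end{lem}

For $j\in\mathbb Z$, put
\[
\mathcal T_jf=\sup_{2^j\le r\le2^{j+1}}\big|A_rf-e^{-4^j\LL}f\big|,\qquad \Pi_j={\bf 1}_{[4^{-j},4^{1-j})}(\LL).
\]
We shall use the following inequality, for scalar and for Hilbert space valued functions:
\begin{equation}\label{SOB}
\sup_{[1,2]}|\varphi|^2\le\int_1^2|\varphi|^2+2\Big(\int_1^2|\varphi|^2\Big)^{1/2}\Big(\int_1^2|\varphi'|^2\Big)^{1/2}.
\end{equation}

Let $\lambda\ge1$ and $\Pi={\bf 1}_{[\lambda,\infty)}(\LL)$. Lemma \ref{LH} and \eqref{SOB}, with $\varphi(r)=\Pi A_rf$, give $\|\Pi A_r\|_{2\to2}\le C\kappa\lambda^{-1/4}$ for $1\le r\le2$. The adjoint $A_r\Pi$ has the same norm. Applying \eqref{SOB} pointwise, and Lemma \ref{LH} again, we get
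\[
\big\|\sup_{1\le r\le2}|A_r\Pi f|\big\|_2\le C\kappa\lambda^{-1/8}\|f\|_2 .
\]
If instead $\lambda\le1$ and $f$ is as in Lemma \ref{LB}, the two lemmas and \eqref{SOB} give $\|\sup_{1\le r\le2}|A_rf-f|\,\|_2\le C\kappa\lambda^{1/4}\|f\|_2$. By the spectral theorem and dilation, it follows that
\begin{equation}\label{ORT}
\|\mathcal T_j\Pi_if\|_2\le C\kappa\,2^{-|i-j|/4}\|\Pi_if\|_2 .
\end{equation}

The rest is the almost orthogonality argument of Carbery \cite{C86}. By interpolation with $L^\infty$, it suffices to treat $1<p<2$. Let $\mathcal N=\|M\|_{p\to p}$; it is at least $1$, and finite by Theorem \ref{TH}. Put
\[
\mathcal S_j=e^{-4^j\LL}-e^{-4^{j+1}\LL},\qquad \mathcal U_lf=\sup_j\mathcal T_j\mathcal S_{j+l}f .
\]
Since $\sum_j\mathcal S_j=I$ strongly on $L^p$, we have $Mf\le P^*f+\sum_l\mathcal U_lf$ for $f\ge0$. As $\|\mathcal S_j\Pi_i\|_{2\to2}\le C4^{-|i-j|}$, \eqref{ORT} and Young's inequality for sequences give
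\begin{equation}\label{U2}
\|\mathcal U_lf\|_2\le\Big(\sum_j\|\mathcal T_j\mathcal S_{j+l}f\|_2^2\Big)^{1/2}\le C\kappa\,2^{-|l|/4}\|f\|_2 .
\end{equation}

Let $q=(1+p)/2$, and consider the map $(f_j)\mapsto(\mathcal T_jf_j)$. Its norm on $L^q(\ell^q)$ is at most $C_p\kappa^{1/q}$, by Proposition \ref{P2}, since $[2^j,2^{j+1}]$ is a union of $\lceil\kappa\rceil$ intervals as in \eqref{PIECE}. Its norm on $L^p(\ell^\infty)$ is at most $C_p\mathcal N$, since $\mathcal T_jf_j\le(M+P^*)(\sup_i|f_i|)$. We linearize the suprema and interpolate, with weights $q/2$ and $1-q/2$. The norm on $L^{p_1}(\ell^2)$ is then at most $C_p\kappa^{1/2}\mathcal N^{1/2}$, for an exponent $p_1\in(q,p)$ depending only on $p$. With the square function estimate in \eqref{ST}, this gives
\[
\|\mathcal U_lf\|_{p_1}\le C_p\,\kappa\,\mathcal N^{1/2}\|f\|_{p_1}.
\]
Interpolating with \eqref{U2}, we get $\|\mathcal U_lf\|_p\le C_p\kappa\mathcal N^{1/2}2^{-c_p|l|}\|f\|_p$. Summing over $l$ gives $\mathcal N\le C_p\kappa\mathcal N^{1/2}$, that is, $\mathcal N\le C_p\kappa^2$. \cqfd

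\subsection{Proof of Lemma \ref{LH}}

Let $o$ be the identity of $\G$. For $\nu=\delta_o/V_1$ we have $m(s)=e^{-ks/N}$. By Lemma \ref{LW}, the corresponding measure $E$ disintegrates as $E_s\,ds$, where $E_s$ is a positive measure on $\G$ of mass $\frac kN(1-\frac kN)e^{-ks/N}$.

By density, we may take $f$ real, bounded and compactly supported, with $\|f\|_2=1$. Put $F(s)=A_{e^{s/N}}f$. By left invariance,
\[
(\partial_s^2+\partial_s-\alpha\Delta)\big(e^{-ks/N}F\big)=-f\star E_s ,
\]
where $\star$ is the group convolution. We have $\|F\|_2\le1$. Also $\|F_s\|_2\le2$, because the kernels of $A_r$ and $A_{r'}$ are at distance at most $2Q|\ln(r/r')|$ in $L^1$.

Fix $\eta\in C_c^\infty((-1,2))$ equal to $1$ on $[0,1]$, and let $z=\eta(s/N)\,{\bf 1}_{[0,\Lambda]}(L)F$ with $\Lambda<\infty$. Then
\[
z_{ss}+z_s+\alpha Lz=h,\qquad \|h(s)\|_2\le C\kappa/N ,
\]
and $z$ and $h$ vanish outside $[-N,2N]$. Put $I_1=\int\|z_s\|_2^2\,ds$ and $I_2=\int\alpha\|L^{1/2}z\|_2^2\,ds$. Pairing the equation with $z$, and then with $z_s$, we find
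\[
I_2-I_1\le C\kappa,\qquad I_1-N^{-1}I_2\le C\kappa N^{-1/2}I_1^{1/2}.
\]
Hence $I_1\le C\kappa^2/N$ and $I_2\le C\kappa^2$. It remains to let $\Lambda\to\infty$ and to return to the variable $r=e^{s/N}$. \cqfd

\subsection{Proof of Lemma \ref{LB}}

Suppose $\|f\|_2=1$, and put $\Lambda=N\lambda$ and $\Psi(x)=\|f(\cdot\,x)-f\|_2^2$. We have $\|\nabla f\|_2^2\le\Lambda$ and $\|Lf\|_2\le\Lambda$. So the bounded smooth function $\Psi$ satisfies
\[
|\nabla\Psi|^2\le4\Lambda\Psi,\qquad\Delta\Psi\le2\Lambda,\qquad\Psi\le\Lambda d_o^2 .
\]
With $j=\lceil\kappa\rceil$, it follows that $\Delta\Psi^j\le4j^2\Lambda\Psi^{j-1}$.

By \eqref{LC}, the function $q_t=t^{-N/2}e^{-d_o^2/4t}$ satisfies $\partial_tq_t\le\Delta q_t$. Its integral $Z(t)$ is a constant multiple of $t^{-k/2}$. Let $I(t)=\int\Psi^jq_t\,d\mu$. Integration by parts, justified by the Gaussian decay, and H\"older's inequality give
\[
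I'\le4j^2\Lambda\,I^{1-1/j}Z^{1/j}.
\]
Moreover $I(t)=O(t^{j-k/2})\to0$ as $t\to0$. Since $k/(2j)\le1/2$, integrating yields
\begin{equation}\label{GI}
\frac1{Z(t)}\int\Psi q_t\,d\mu\le\Big(\frac{I(t)}{Z(t)}\Big)^{1/j}\le8j\Lambda t .
\end{equation}

Put $\varphi(r)=A_r\Psi(o)$, so that $\|A_rf-f\|_2^2\le\varphi(r)$. The left-hand side of \eqref{GI} is the expectation of $\varphi(2\sqrt{t\xi})$, where $\xi$ has the Gamma distribution of parameter $Q_*=Q/2+1$. The event $Q_*/10\le\xi\le10Q_*$ has probability at least $c$. On this event, $2\sqrt{t\xi}$ covers $[1,2]$ when $t$ runs over $[1/(40Q_*),10/Q_*]$. Integrating \eqref{GI} against $dt/t$ over this interval, we get
\[
\int_1^2\varphi(r)\,dr\le C\,\frac{j\Lambda}Q\le C\kappa^2\lambda ,
\]
because $N/Q\le\kappa$. \cqfd

\section{Appendix I. The Grushin operator}

Let $\Delta=\Delta_x+|x|^2\partial_u^2$ on $\R^n_x\times\R_u$, with the Lebesgue measure. We check \eqref{LC} and \eqref{VG} with $N=n+C$, $Q=n+1$ and $K=C$. Then \eqref{M1} gives the bound $C\ln^2(n+1)$ announced in the introduction.

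By \cite[(1.6), (1.7)]{Li12}, $V((x,u),r)$ is comparable to $c_nr^{n+1}(r+|x|)$, with absolute constants. Since $|x-x'|\le d((x,u),(x',u'))$, \eqref{VG} follows.

For \eqref{LC}, we may translate in $u$ and take $y=(x_0,0)$. For $(x,u)\ne y$, minimizing over the vertical controls gives
\[
d_y^2(x,u)=\min_\gamma\Big\{\int_0^1|\gamma'|^2dt+\frac{u^2}{I(\gamma)}\Big\},\qquad I(\gamma)=\int_0^1|\gamma|^2dt ,
\]
where $\gamma$ runs over the paths from $x_0$ to $x$ in $\R^n$. A minimizer satisfies $\gamma''+\tau^2\gamma=0$ with $\tau=|u|/I(\gamma)$. Take a nonzero variation $(c_1\sin\pi t+c_2\sin2\pi t)e_1$ orthogonal to $\gamma$ in $L^2$. The second variation shows that $\tau\le2\pi$. By compactness, applied to each coordinate of $\gamma$, we deduce that $\sup_t|\gamma(t)|^2\le CI(\gamma)$.

The smooth function
\[
\phi(\xi,\eta)=\int_0^1|\gamma'+\xi|^2dt+\frac{(u+\eta)^2}{I(\gamma+t\xi)}
\]
majorizes $d_y^2(x+\xi,u+\eta)$ near the origin, with equality at the origin. Since $|\int_0^1t\gamma\,dt|^2\le I(\gamma)/3$,
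\[
(\Delta_\xi+|x|^2\partial_\eta^2)\phi(0,0)\le2n+\frac83\tau^2+\frac{2|x|^2}{I(\gamma)}\le2n+C .
\]
Moreover $I(\gamma)\ge c\max(|u|,|x|^2,|x_0|^2)$ is locally bounded below away from $y$. So these barriers make $d_y^2$ locally semiconcave there, and $\Delta d_y^2\le2n+C$ holds in the sense of distributions away from $y$. Cutting off a test function on $B(y,\varepsilon)$ produces an error $O(V(y,2\varepsilon))$, because $|\nabla d_y^2|=2d_y$. Hence the inequality holds on the whole space.

\section{Appendix II. On the hypothesis \eqref{VG}}

Let $Y$ be a compact surface of positive nonconstant curvature, and let $X=Y^j$, so that $\mathrm{Ric}>0$. We show that for each $1<p<\infty$, $\|M\|_{p\to p}$ grows exponentially with $j$. By interpolation, so does the weak $(1,1)$ norm.

By the expansion of the volume of small balls, the function $Z(x)=\int_Ye^{-\lambda d(x,y)^2}dy$ is nonconstant when $\lambda$ is large. Fix such a $\lambda$ and put
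\[
\mathcal Gf(x)=\frac1{Z(x)}\int_Ye^{-\lambda d(x,y)^2}f(y)\,dy .
\]
At each point of $X$, $\mathcal G^{\otimes j}f$ is a convex combination of centered ball averages of $f$. Hence $\|M\|_{p\to p}\ge\|\mathcal G\|_{p\to p}^j$.

We have $\mathcal G1=1$. If $\|\mathcal G\|_{p\to p}=1$, the constant function is extremal, and the first variation gives $\int_Ye^{-\lambda d(x,y)^2}Z(x)^{-1}dx=1$ for all $y$. At a maximum point $y$ of $Z$, this forces $Z$ to be constant, a contradiction. Thus $\|\mathcal G\|_{p\to p}>1$.

\end{document}
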